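# Spherical $t$-designs on $\mathbb S^2$ with fewer than $\frac34t^2$ points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c>4/(\sqrt3\,\pi)=0.7351\ldots$. We prove that for all large $t$ and every $N\ge ct^2$ there is a well-separated spherical $t$-design on $\mathbb S^2$ with exactly $N$ points. The best previously proved constant was $54$. In particular, $t$-designs with $(t+1)^2$ points exist for all large $t$, as conjectured by Chen and Womersley. We also prove that there are positive cubature formulas of degree $t$ with $(0.3675\ldots+o(1))\,t^2$ nodes, improving the constant $13/32$.

## 1. Introduction

A finite set $X\subset\mathbb S^2$ is a *spherical $t$-design* if every polynomial of degree at most $t$ has the same average over $X$ as over the sphere. If arbitrary positive weights are allowed, one speaks of a *positive cubature formula of degree $t$*.

Such rules underlie hyperinterpolation [16] and the discretization of integral equations on the sphere. For example, Wu's sharp analysis of Sloan iteration [17] assumes positive rules of degree $t$ with $O(t^2)$ nodes. His computations, like many in this field, use $t$-designs with $(t+1)^2$ points. These have been known to exist for only finitely many $t$.

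### Previous results

Delsarte, Goethals and Seidel [9] proved that a $t$-design has at least $t^2/4$ points. Yudin [19] raised the asymptotic constant to $0.272\ldots$. Bondarenko, Radchenko and Viazovska [3, 4] proved that well-separated $t$-designs exist for all $N\ge Ct^2$, with a very large $C$.

Chen and Womersley [6] conjectured that $t$-designs with $(t+1)^2$ points exist for every $t$. Chen, Frommer and Lang [5] verified this for $t\le100$ by interval arithmetic; see [1] for later computations. Hardin and Sloane [10] conjectured that $(\frac12+o(1))t^2$ points suffice.

The best explicit bound is $54t^2$, due to Xu and Xu [18]. They report that computer assistance lowers $54$ to $35$, and they ask whether a constant at most $1$ can be reached for large $t$.

For positive cubature, the Gauss product rule has $(\frac12+o(1))t^2$ nodes, and McLaren's parameter count [15] suggests $t^2/3$. The best known upper bound is $(\frac{13}{32}+o(1))t^2$, due to Cheng and Yu [7].

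### New results

**Theorem A.** *Let $c>\dfrac4{\sqrt3\,\pi}=0.7351\ldots$. There are $t_0$ and $\delta>0$ such that, for all $t\ge t_0$ and every integer $N\ge ct^2$, there is a spherical $t$-design of exactly $N$ points with mutual distances at least $\delta N^{-1/2}$.*

**Corollary.** *For every sufficiently large $t$ there is a spherical $t$-design on $\mathbb S^2$ consisting of $(t+1)^2$ distinct points.*

**Theorem B.** *There are positive cubature formulas of degree $t$ on $\mathbb S^2$ with at most $\left(\dfrac2{\sqrt3\,\pi}+o(1)\right)t^2$ nodes.*

Thus, for large $n$, hyperinterpolation of degree $n$ is possible with fewer than $2.95n^2$ equally weighted samples, or fewer than $1.48n^2$ positively weighted samples.

We do not reach the conjectured constants $\frac12$ and $\frac13$. The proof uses compactness and gives no value for $t_0$. We also do not prove the finer assertion in [6] that a design exists near an extremal interpolation system.

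### Method

We first place $\lfloor N/2\rfloor$ points in rows, arranged like the stripes on a volleyball. On the scale $1/t$ this set looks everywhere like an exact planar quadrature rule, even at the seams. We then double each point and pull the two copies slightly apart. This controls second derivatives as well as first derivatives, which is enough to remove the remaining error.

The use of Brouwer's theorem follows [3]. The use of local limits goes back to Beurling [2]; see [14] for the sphere. Rows with varying numbers of points are familiar from reduced Gaussian grids [11].

## 2. Preliminaries

All objects belong to a sequence along which $t\to\infty$. Constants $C,c',\ldots$ do not depend on the index of the sequence.

Let $S$ be the sphere **of radius $t$**. Let $\mathcal P$ be the space of real polynomials of degree at most $t$ on $S$, and let $\mathcal P_0$ be its subspace of mean zero. Put
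$$\|P\|=\int_S|\nabla P|,$$
and let $\|\cdot\|_*$ be the dual norm on $\mathcal P_0^*$. Norms in $L^r$ are written $\|\cdot\|_r$. Rescaling the Poincaré, Sobolev and trace inequalities of the unit sphere gives
$$t^{-1}\|P\|_1+\|P\|_2+\int_\Gamma|P|\le C\|P\|\qquad(P\in\mathcal P_0)\tag{2.1}$$
for every great circle $\Gamma$.

Let $L_1,L_2,L_3$ generate the rotations about the coordinate axes with angular velocity $1/t$. These vector fields preserve $\mathcal P$, and $\nabla P=\sum_a(L_aP)L_a$.

### A localized kernel

Fix constants $D>0$ and $\sigma>1$ with $D\sigma<2\pi$; they will be specified later. Let $\eta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[\sigma,\infty)$. With $\mathsf P_\ell$ the Legendre polynomials, the kernel
$$\mathcal K(p,p')=\frac1{4\pi t^2}\sum_{\ell\ge0}\eta(\ell/t)(2\ell+1)\,\mathsf P_\ell\!\left(\cos\frac{\operatorname{dist}(p,p')}t\right)$$
reproduces $\mathcal P$. The standard localization estimate [8, §2.6] states that, for all $j$ and $r$,
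$$|\nabla_p^j\mathcal K(p,p')|\le C_{j,r}\,(1+\operatorname{dist}(p,p'))^{-r}.\tag{2.2}$$

For a function or vector field $g$, put
$$g^\sharp(p)=\int_S(1+\operatorname{dist}(p,p'))^{-3}|g(p')|\,dp',\qquad MP=(\nabla P)^\sharp .$$
Applying (2.2) to $P$ and to $L_aP$, and using the triangle inequality, we get
$$|\nabla^jP|\le C_jP^\sharp,\qquad|\nabla^{j+1}P|\le C_jMP,\qquad g^\sharp(p)\le(1+\operatorname{dist}(p,p'))^3g^\sharp(p').\tag{2.3}$$
If $Z$ has boundedly many points in each unit ball, then
$$\int_Sg^\sharp+\sum_{p\in Z}g^\sharp(p)\le C\|g\|_1.\tag{2.4}$$

### Blow-ups

To *blow up* at base points $o\in S$ means to use normal coordinates at $o$ and pass to a subsequence along which the objects under consideration converge locally in $\mathbb R^2$.

By the Mehler–Heine formula, $\mathcal K(p,p')$ converges to $k(p-p')$, where $\widehat k(\xi)=\eta(|\xi|)$. Let $\mathcal B$ be the space of real functions on $\mathbb R^2$ of polynomial growth whose Fourier transforms are supported in $\{|\xi|\le\sigma\}$.

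Suppose $P\in\mathcal P$ and $|P(p)|\le C(1+\operatorname{dist}(p,o))^4$. By (2.2), a subsequence converges locally, with all derivatives, to a function $f$. Dominated convergence gives $f=f*k$, so $f\in\mathcal B$. The restriction of $f$, or of any derivative of $f$, to a line is an entire function of exponential type at most $\sigma$ with polynomial growth on $\mathbb R$.

### Counting zeros

We use the following consequence of the Cartwright–Levinson theorem ([12, §III.H], [13, Lecture 17]).

> **(CL)** A nonzero entire function of exponential type at most $\sigma$, with polynomial growth on $\mathbb R$, has at most $(\sigma/\pi+o(1))r$ zeros, counted with multiplicity, in each of $[0,r]$ and $[-r,0]$.

Since $D\sigma<2\pi$, we can fix an integer $K\ge3$ with
$$\frac{2K-3}{KD}>\frac\sigma\pi .$$

**Lemma 1.** *Let $g$ be a real entire function of exponential type at most $\sigma$, with polynomial growth on $\mathbb R$. Let $u_j=u_0+jd$, where $0<|d|\le D$. Suppose that $g(u_j)=0$ and $g'(u_j)\le0$ for all $j\ge0$ outside one residue class modulo $K$. Then $g=0$.*

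*Proof.* Suppose $g\ne0$, and consider a block of $K-1$ consecutive points satisfying the hypothesis. Each is either a multiple zero or a simple zero with $g'<0$.

Between two successive points of the second kind, $g$ has an odd number of zeros, counted with multiplicity. That number therefore exceeds twice the number of points of the block lying between them. It follows that the interval spanned by the block contains at least $2(K-1)-1$ zeros.

So the zeros have lower density at least $(2K-3)/(KD)$ on a half-line. This contradicts (CL). ∎

We also use a standard form of Brouwer's theorem.

**Lemma 2.** *Let $V$ be a finite-dimensional normed space, and let $P\mapsto\Lambda_P$ be a continuous map from its closed unit ball to $V^*$. If $\Lambda_P(P)>0$ on the unit sphere, then $\Lambda_P=0$ for some $P$.*

## 3. The initial configuration

In Sections 3–6 we fix $c>4/(\sqrt3\pi)$, let $N\to\infty$, and put
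$$t=\lfloor\sqrt{N/c}\rfloor,\qquad N_0=\lfloor N/2\rfloor,\qquad\rho=\frac2{\sqrt3},\qquad D=\sqrt{8\pi\rho/c}.$$
A design of degree $t$ is also a design of every lower degree, so it suffices to prove Theorem A for this $t$. The hypothesis on $c$ says exactly that $D<2\pi$. Fix $\sigma\in(1,2\pi/D)$.

Let $m=N_0/(4\pi t^2)$, so that $m\to\rho/D^2$. For a set $Y\subset S$ of $N_0$ points, put
$$E_Y(P)=\sum_{p\in Y}P(p)-m\int_SP .$$

A *row set* is a planar set of the form
$$\{(a_j+id)e+(b_0+jb)\nu:\ i,j\in\mathbb Z\},\qquad0<d,b\le D,\quad db=D^2/\rho,$$
where $e,\nu$ are orthonormal and the shifts $a_j$ are arbitrary. Since $D\sigma<2\pi$, Poisson summation, first along the rows and then across them, gives
$$\sum_{p\in Z}k(p)=\frac1{db}\int_{\mathbb R^2}k\qquad\text{for every row set }Z.\tag{3.1}$$

The points of $Y$ will be called *sites*. Each site carries an orthonormal frame $(e,\nu)$ and one of three labels: *type I*, *type II* or *inactive*. In a blow-up we let frames and labels converge too.

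A *good ray* in a limit is a progression $\{p+jde:j\ge0\}$ of sites, with $0<d\le D$, such that:

- all its sites have first frame vector $\pm e$;
- the sites in one residue class of $j$ modulo $K$ have type II, and all others have type I.

**Proposition 3.** *For large $N$ there are labelled sets $Y\subset S$ of $N_0$ sites with $\|E_Y\|_*\le C$ and the following properties.*

- **(R1)** *The sets are uniformly separated, and every blow-up limit is a row set.*
- **(R2)** *In every limit, the line through a type I site in its direction $e$ contains a good ray.*
- **(R3)** *In every limit there are parallel lines $\ell+jb\nu$, $j=0,1,2,\ldots$, each containing a good ray. Here $\nu$ is a unit normal to $\ell$ and $0<b\le D$.*
- **(R4)** *There are inactive sites $p_0,p_1,\ldots$ such that, in suitable normal coordinates at $p_0$, we have $p_j\to(jD,0)$ for each fixed $j$.*

*Proof.* We construct the set on the unit sphere and then dilate by $t$.

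**Step 1: rows.** Let $u_0=1/\sqrt3$. Let $h$ be the odd function with
$$h'(u)=\begin{cases}\rho/\sqrt{1-u^2},&|u|\le u_0,\\ \sqrt2,&|u|\ge u_0.\end{cases}$$
Its derivative is positive and Lipschitz. Choose a real number $n=\sqrt{N_0/(4\pi\rho)}+O(1)$ with $nh(u_0)\in\mathbb Z$. Then $t/n\to D$.

Divide the sphere into six closed faces according to which of $\pm x,\pm y,\pm z$ is largest. The *row function* of a face is

- $nh(x)$ on the two faces where $|z|$ is largest,
- $nh(y)$ on the two faces where $|x|$ is largest,
- $nh(z)$ on the two faces where $|y|$ is largest.

The *rows* of a face are the integer level sets of its row function within that face. This system is invariant under sign changes and cyclic permutations of the coordinates. We therefore describe only the face $F=\{z\ge|x|,|y|\}$.

Write $y=\sqrt{1-x^2}\sin\varphi$ and $z=\sqrt{1-x^2}\cos\varphi$. The area element is $dx\,d\varphi$, and
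$$F=\{|x|\le1/\sqrt2,\ |\varphi|\le\Phi(x)\}.$$
Here $\Phi=\pi/4$ for $|x|\le u_0$, and $\cos\Phi=|x|/\sqrt{1-x^2}$ otherwise. Each row is an arc on which $x$ is constant.

On a row, put $\Omega=n\rho/h'(x)$ and
$$(\psi,\gamma)=\begin{cases}\big(-\operatorname{sgn}(y)\,nh(z),\ z-|y|\big),&|x|\le u_0,\\ \big(nh(y),\ z-|x|\big),&|x|>u_0.\end{cases}$$
Near each end of the row, $\psi$ is, up to sign, the row function of the adjacent face. The function $\gamma$ vanishes at the ends, increases toward the middle, and satisfies $\gamma\ge c'(\Phi-|\varphi|)^2$.

The derivative of $\psi$ with respect to $\varphi$ is $\sqrt2\,n|y|$ in the first case (for $y\neq0$) and $n\rho z/\sqrt{x^2+z^2}$ in the second. In both cases it equals $\Omega$ at the ends of the row; this is the reason for the choice of $h$. More precisely,
$$|\psi'-\Omega|\le Cn\gamma.\tag{3.2}$$

**Step 2: sites.** On each row, consider the affine functions $\theta$ of $\varphi$ for which $\theta-\psi$ is an integer at both ends. Choose one whose slope $\theta'$ is nearest to $\Omega$. If the row is a single point, put $\theta=0$ and $\theta'=\Omega$.

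The sites of the row are the points where $\theta\in\mathbb Z$. Let $Y$ be the set of all sites. A point belonging to several rows is counted once.

By construction,
$$\Phi\,|\theta'-\Omega|\le C.\tag{3.3}$$
If $|x|>u_0$, the affine interpolant of $\psi$ is a competitor, so (3.2) also gives $|\theta'-\Omega|\le Cn\Phi^2$. Hence, on every row,
$$|\theta'-\Omega|\le Cn^{1/3}.\tag{3.4}$$

Fix $R$. A point of a row with $\gamma\le R/n$ is within $C\sqrt{R/n}$ of the nearer end. Let $r$ be the integer value of $\theta-\psi$ at that end. Integrating (3.2) and (3.4) gives
$$|\theta-\psi-r|\le C_R\,n^{-1/6}\qquad\text{where }\gamma\le R/n.\tag{3.5}$$

**Step 3: cardinality and error.** Let $P$ be a smooth function. By (3.3), on each row,
$$\sum_{\text{sites}}P=\Omega\int_{-\Phi}^{\Phi}P\,d\varphi+O\Big(\sup_{\rm row}|P|+\operatorname{Var}_{\rm row}P\Big).$$
Put $J(x)=\frac\rho{h'(x)}\int_{-\Phi(x)}^{\Phi(x)}P\,d\varphi$, which vanishes at $x=\pm1/\sqrt2$. The main terms of the rows in $F$ add up to
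$$n\sum_{nh(x)\in\mathbb Z}J(x)=\rho n^2\int_FP\,dx\,d\varphi+O(n\operatorname{Var}J).$$

Taking $P=1$ gives $|Y|=4\pi\rho n^2+O(n)=N_0+O(n)$. The face $F$ has at least $c'n$ rows with $|x|\le1/2$. On these rows, change the value of $\theta$ at one end by bounded integers so that $|Y|=N_0$ exactly. Estimates (3.3)–(3.5) remain valid.

Now dilate to $S$, and let $P\in\mathcal P_0$. Each unit ball meets boundedly many rows. By (2.3) and (2.4), the sum of the variations of $P$ along all rows is therefore at most $C\|P\|$.

The ends of the rows lie on six great circles. By (2.1), (2.3) and (2.4), the sum of $|P|$ over these ends is at most $C\|P\|$. These two bounds control the sum of the row suprema, as well as the correction for sites lying in several rows.

Finally, differentiating $J$ and using (2.1) gives
$$\operatorname{Var}J\le C\Big(t^{-2}\|P\|_1+t^{-1}\|P\|+t^{-1}\int_{\rm edges}|P|\Big)\le Ct^{-1}\|P\|.$$
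Summing over the six faces and using $\int_SP=0$, we obtain $\|E_Y\|_*\le C$.

**Step 4: proof of (R1).** Put $\mu(x)=h'(x)\sqrt{1-x^2}$. Then $1\le\mu\le\rho$ on $F$. In a blow-up, the rows of $F$ become parts of parallel lines at distance $b=D/\mu$. By (3.4), the spacing of the sites tends to $d=D\mu/\rho$. Thus $b,d\le D$ and $bd=D^2/\rho$. If the distance from the base point to the edges tends to infinity, the limit is a row set.

Suppose next that the base point stays at bounded distance from an edge, while its distance from the vertices tends to infinity. After subtracting integers, the row functions of the two adjacent faces converge to affine functions. Their linear parts are independent, by (3.2). Let $\Lambda$ be the translated lattice on which both limits are integers. It is a row set.

By (3.5), every limit of sites belongs to $\Lambda$, and every point of $\Lambda$ off the edge is the limit of exactly one site.

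Let $p\in\Lambda$ lie on the edge. It is the limit of crossing points $p'$ of two circles, one an integer level set of each row function. On a row, $\theta$ and $\psi$ both increase and differ by an integer at the end. If both ends approach $p$, the two integers agree, by (3.5). Consequently the row on either circle supplies a site tending to $p$ exactly when that row contains $p'$.

If $p'$ is off the edge, it belongs to exactly one of the two rows. If $p'$ is on the edge, it is itself the site in both rows. So $p$ is again the limit of exactly one site.

Finally, suppose the base point stays at bounded distance from a vertex. We may take the vertex as the origin. After subtracting the integer $nh(u_0)$, the functions $nh(|x|)$, $nh(|y|)$, $nh(|z|)$ converge to linear forms with sum zero. Any two of these define the same lattice $\Lambda$, so the preceding argument applies at every nonzero point. The vertex itself is a site in all three faces, and no other site tends to it.

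In every case each limit point comes from exactly one site. Blowing up at a closest pair of sites therefore proves uniform separation.

**Step 5: labels.** Declare inactive:

- the sites on edges;
- the sites on the first and last row of each face;
- the sites on the row $x=0$ of $F$.

Since $\mu(0)=\rho$, the row $x=0$ gives (R4).

On each remaining row, number the sites consecutively. Give a non-edge site type II if its number is divisible by $K$, and type I otherwise. Let $e$ be tangent to the row.

A row that is neither first nor last has $\Phi\ge c'n^{-1/2}$, so it has at least $c'\sqrt n$ sites. From any of its sites, the number of further sites tends to infinity in at least one direction. This proves (R2).

For (R3), consider a face containing the base point. Its limit is a plane, a half-plane or a sector. A sector contains one of the two row directions in its interior: at the vertex $(u_0,u_0,u_0)$ of $F$, that direction is $(0,-1,1)$. In each case, infinitely many consecutive limiting lines have a ray in the interior of the limiting face. At most one of these lines comes from an inactive row. This proves (R3). ∎

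## 4. Making the error tend to zero

**Lemma 4.** *Let $Y$ satisfy (R1). Let $v$ be uniformly bounded functions on $S$ with $\|\nabla v\|_\infty\to0$. Then, uniformly for $Q\in\mathcal P$,*
$$\Big|\sum_{p\in Y}v(p)Q(p)-m\int_SvQ\Big|\le o(1)\|Q\|_1.$$

*Proof.* Since $Q=\int_S\mathcal K(\cdot,o)Q(o)\,do$, it suffices to show that the error for $\mathcal K(\cdot,o)$ tends to zero uniformly in $o$. Blow up at any sequence of points $o$. The functions $v$ tend to a constant, and $Y$ tends to a row set. By (2.2) and separation, we may pass to the limit in the sum and the integral. The limiting error is zero by (3.1). ∎

**Proposition 5.** *The sets in Proposition 3 can be chosen so that $\|E_Y\|_*\to0$.*

*Proof.* Start with $Y$ from Proposition 3. By the Hahn–Banach theorem there are functions $U_a$ with $\|U_a\|_\infty\le C$ and
$$E_Y(P)=\sum_{a=1}^3\int_SU_a\,L_aP\qquad(P\in\mathcal P).$$
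By Lemma 4, $|E_Y(Q)|\le\varepsilon\|Q\|_1$ for some $\varepsilon\to0$. Choose $R\to\infty$ with $\varepsilon R\to0$ and $R\le\sqrt t$.

Let $\mathcal A$ be convolution with a smooth nonnegative zonal bump of radius $R$ and integral one. This operator is self-adjoint, preserves $\mathcal P$, and commutes with each $L_a$. It satisfies $\|P-\mathcal AP\|_1\le CR\|P\|$.

The functions $v_a=\mathcal AU_a$ are bounded and satisfy $|\nabla v_a|\le C/R$. Moreover,
$$E_Y(P)=E_Y(\mathcal AP)+E_Y(P-\mathcal AP)=\sum_a\int_Sv_aL_aP+o(1)\|P\|.\tag{4.1}$$

Let $Y_\tau$, $0\le\tau\le1$, be the image of $Y$ under the flow of $-m^{-1}\sum_av_aL_a$. Keep the labels, and transport and orthonormalize the frames. The vector field is bounded and its derivative tends uniformly to zero. In every blow-up its flow therefore converges, locally in $C^1$, to a translation. So $Y_\tau$ satisfies (R1)–(R4) for every sequence of times $\tau\in[0,1]$.

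Lemma 4 now gives, uniformly in $\tau$,
$$\frac d{d\tau}E_{Y_\tau}(P)=-\frac1m\sum_a\sum_{p\in Y_\tau}v_a(p)L_aP(p)=-\sum_a\int_Sv_aL_aP+o(1)\|P\|.$$
Integrating over $[0,1]$ and using (4.1) yields $\|E_{Y_1}\|_*\to0$. ∎

From now on, $Y$ is the set given by Proposition 5.

## 5. Splitting double points

At a site with frame $(e,\nu)$, write
$$H_{11}=\nabla^2P(e,e),\qquad H_{12}=\nabla^2P(e,\nu),\qquad H_{22}=\nabla^2P(\nu,\nu).$$
With $u^\pm=\max(\pm u,0)$, define
$$G=\sum_{\rm I}\big(|\nabla P|+H_{11}^+\big),\qquad A=\sum_{\rm I}H_{11}^-,\qquad B=\sum_{\rm I}|H_{12}|,\qquad T=\sum_{\rm II}H_{22}^+,$$
where each sum runs over the sites of the indicated type.

**Lemma 6.**

(a) *For every $\varepsilon>0$ there is $C_\varepsilon$ such that $A\le\varepsilon\|P\|+C_\varepsilon G$ for all large $N$ and all $P\in\mathcal P$.*

(b) *There is $c_1>0$ such that $G+A+B+T\ge c_1\|P\|$ for all large $N$ and all $P\in\mathcal P$.*

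*Proof.* A subscript $(o,R)$ restricts a sum to the sites within distance $R$ of $o$.

(a) We claim that for every $\varepsilon>0$ there is $R$ such that
$$H_{11}^-(o)\le\varepsilon MP(o)+R\,G_{o,R}\tag{5.1}$$
for all $N\ge R$, all $P$, and all type I sites $o$.

If not, take counterexamples with $R\to\infty$, normalized by $P(o)=0$ and $MP(o)=1$. By (2.3), the left side is bounded, so $G_{o,R}\to0$. Also by (2.3), we can blow up at $o$ and obtain a limit $f\in\mathcal B$. It satisfies $\nabla f=0$ and $\partial_e^2f\le0$ at every type I site, and $\partial_e^2f(0)\le-\varepsilon$.

By (R2) and Lemma 1, $\partial_ef$ vanishes on the whole line through $0$ in direction $e$. This is a contradiction, and (5.1) follows.

Sum (5.1) over all type I sites, use (2.4), and rename $\varepsilon$.

(b) We claim likewise that for every $\varepsilon>0$ there is $R$ such that
$$|\nabla P(o)|\le\varepsilon MP(o)+R\,(G+A+B+T)_{o,R}\tag{5.2}$$
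for all $N\ge R$, all $P$, and all $o\in S$.

If not, the same normalization gives $f\in\mathcal B$ with $|\nabla f(0)|\ge\varepsilon$ and
$$\nabla f=\partial_e\nabla f=0\ \text{ at type I sites},\qquad\partial_\nu^2f\le0\ \text{ at type II sites}.$$
Choose Cartesian coordinates $(u,v)$ in which the lines in (R3) are $v=jb$, $j\ge0$. We apply Lemma 1 three times.

1. Applied to $f_u$ and $f_v$ along each of these lines, it shows that $\nabla f$ vanishes on all of them.
2. Hence $f_u=f_{uv}=0$ on these lines. Applied to $f_u(u,\cdot)$ for each $u$, the lemma gives $f_u=0$ everywhere.
3. So $f$ depends only on $v$, and $f'(jb)=0$. Each line contains a type II site, so $f''(jb)\le0$. The lemma gives $f'=0$.

This contradiction proves (5.2). Integrate (5.2) over $o\in S$, use (2.4), and choose $\varepsilon$ small. ∎

Call a site *active* if it has type I or II. Fix $r_0>0$ smaller than both $D/\rho$ and the separation of $Y$.

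**Proposition 7.** *There are $\varepsilon_0,\delta_0>0$ such that the following holds for all large $N$. For every $E\in\mathcal P_0^*$ with $\|E\|_*\le\varepsilon_0$, there are points $p^\pm$, one pair for each active site $p$, with*
$$\operatorname{dist}(p^\pm,p)\le r_0/4,\qquad\operatorname{dist}(p^+,p^-)\ge\delta_0,$$
*and*
$$E(Q)+\sum_{p\ \rm active}\big(Q(p^+)+Q(p^-)-2Q(p)\big)=0\qquad(Q\in\mathcal P_0).\tag{5.3}$$

*Proof.* For a scalar or vector $u$, put
$$[u]=\frac u{\max(|u|,t^{-3})}.$$
This is continuous in $u$, has norm at most one, and satisfies $u\cdot[u]\ge\max(0,|u|-t^{-3})$.

We will choose constants $\kappa,\lambda,s\in(0,1)$, in that order. Given $P\in\mathcal P_0$, define tangent vectors $w$ and $\zeta$ at each active site:
$$\begin{aligned}\text{type I:}\quad&w=\big(\lambda+(1-\lambda)[H_{11}^+]\big)e+\lambda\kappa[H_{12}]\,\nu,&\zeta&=[\nabla P];\\ \text{type II:}\quad&w=\big(\lambda\kappa+(1-\lambda\kappa)[H_{22}^+]\big)\nu,&\zeta&=0.\end{aligned}$$
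Set
$$p^\pm=\exp_p\big(\pm sw+\tfrac12s^2\zeta\big).$$
These points depend continuously on $P$. Since $\lambda\kappa\le|w|\le\sqrt2$, they satisfy the required distance bounds when $s$ is small, with $\delta_0=s\lambda\kappa$.

Taylor's formula and (2.3) give
$$P(p^+)+P(p^-)-2P(p)=s^2\big(\zeta\cdot\nabla P+\nabla^2P(w,w)\big)+O\big(s^3MP(p)\big).$$
At a type I site, the expression multiplying $s^2$ is at least
$$|\nabla P|+H_{11}^+-\lambda^2H_{11}^-+\lambda^2\kappa|H_{12}|-C\lambda^2\kappa^2MP(p)-3t^{-3}.$$
At a type II site it is at least
$$H_{22}^+-C\lambda^2\kappa^2MP(p)-t^{-3}.$$

Let $\|P\|=1$, and let $\Delta$ be the sum in (5.3) with $Q=P$. There are $O(t^2)$ sites, so (2.4) yields
$$s^{-2}\Delta\ge G+T-\lambda^2A+\lambda^2\kappa B-C_1\lambda^2\kappa^2-C_2s-o(1),$$
where $C_1,C_2$ do not depend on $\kappa,\lambda,s$. By Lemma 6(b), $B\ge c_1-G-A-T$. Therefore
$$s^{-2}\Delta\ge(1-\lambda^2\kappa)(G+T)-2\lambda^2A+\lambda^2\kappa(c_1-C_1\kappa)-C_2s-o(1).$$

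Take $\kappa=\min(\frac12,c_1/(4C_1))$. Apply Lemma 6(a) with $\varepsilon=\kappa c_1/8$, and choose $\lambda$ so that $2\lambda^2C_\varepsilon\le\frac12$. Then
$$s^{-2}\Delta\ge\tfrac12\lambda^2\kappa c_1-C_2s-o(1).$$
Fix $s$ so small that the right side is at least $\frac14\lambda^2\kappa c_1$ for all large $N$. Put $\varepsilon_0=\frac18s^2\lambda^2\kappa c_1$.

Let $\Lambda_P(Q)$ be the left side of (5.3), formed with the points defined by $P$. If $\|P\|=1$, then $\Lambda_P(P)\ge2\varepsilon_0-\varepsilon_0>0$. Lemma 2 gives a polynomial $P$ with $\Lambda_P=0$. ∎

## 6. Proof of Theorem A

Start with two copies of every site of $Y$. If $N$ is even, this gives $N$ points, and we put $E'=0$.

**Adding one point when $N$ is odd.** Fix a large integer $L$ and put $D'=DL/(L+1)$. In the coordinates of (R4), remove one copy of each of $p_1,\ldots,p_{L-1}$, and insert the $L$ points $(jD',0)$, $1\le j\le L$. The sum of a polynomial changes by
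$$E'(P)=\sum_{j=1}^LP(jD',0)-\sum_{j=1}^{L-1}P(p_j).$$
We claim that
$$\limsup_{N\to\infty}\|E'\|_*\le CL^{-1/2},\tag{6.1}$$
with $C$ independent of $L$.

Let $P\in\mathcal P_0$ with $\|P\|=1$. By (2.1) and (2.2), $\|P\|_2+\|P\|_\infty\le C$. Every blow-up limit $f$ at $p_0$ therefore belongs to $\mathcal B$ and satisfies $\|f\|_2\le C$. Its restriction $g=f(\cdot,0)$ has spectrum in $[-\sigma,\sigma]$. By Plancherel and Cauchy–Schwarz, $\|g\|_{L^2(\mathbb R)}\le C$.

The corresponding limit of $E'(P)$ is $\frac1{2\pi}\int_{-\sigma}^\sigma\widehat g\,W$, where
$$W(\xi)=\sum_{j=0}^Le^{ijD'\xi}-\sum_{j=0}^{L-1}e^{ijD\xi}=(e^{iLD\xi}-1)\left(\frac1{e^{iD'\xi}-1}-\frac1{e^{iD\xi}-1}\right).$$
Since $D\sigma<2\pi$, both denominators have modulus at least $c'|\xi|$ on $[-\sigma,\sigma]$. Hence $|W(\xi)|\le C\min(1,(L|\xi|)^{-1})$ there, and Cauchy–Schwarz proves (6.1).

Fix $L$ so that $\|E'\|_*\le\varepsilon_0/3$ for all large $N$. The inserted points are at distance at least $D/(L+1)-o(1)$ from the sites of their own row. They are at distance at least $D/\rho-o(1)$ from all other sites.

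**Separating the inactive pairs.** At each inactive site that is still doubled, move one copy by a small fixed distance $\delta_1$. By (2.3) and (2.4), the resulting change $E''$ satisfies $\|E''\|_*\le C\delta_1$. Choose $\delta_1<r_0/4$ so that this is at most $\varepsilon_0/3$. In the odd case, also require $\delta_1<D/(4(L+1))$.

**Splitting the active pairs.** The sum of $P\in\mathcal P_0$ over the present $N$ points is $E(P)$, where
$$E=2E_Y+E'+E''.$$
By Proposition 5, $\|E\|_*\le\varepsilon_0$ for large $N$. Replace the two copies of each active site by the points $p^\pm$ of Proposition 7.

By (5.3), every $P\in\mathcal P_0$ now has sum zero over the $N$ points, so they form a $t$-design. Their mutual distances on $S$ are bounded below by a positive constant. After rescaling to the unit sphere, they are at least $c'/t\ge\delta N^{-1/2}$. ∎

## 7. Proof of Theorem B

When weights are allowed, a partition of unity replaces the construction of Section 3. Fix $\varepsilon>0$, put $D=2\pi/(1+\varepsilon)$, and choose $\sigma\in(1,1+\varepsilon)$.

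**The initial rule.** Choose a finite smooth partition of unity $(\chi_\alpha)$ on the unit sphere such that:

- each $\chi_\alpha$ is nonnegative and supported in the domain of an area-preserving, $(1+\varepsilon)$-bi-Lipschitz smooth chart $F_\alpha$;
- the areas of the supports add up to at most $4\pi(1+\varepsilon)$.

To obtain one, slightly enlarge the triangles of a fine triangulation and use Lambert's equal-area projections. Dilate the sphere and the charts by $t$.

Let $\Lambda$ be the equilateral triangular lattice with side $2\pi/(1+\varepsilon)^2$. Its covolume is
$$a=\frac{2\sqrt3\,\pi^2}{(1+\varepsilon)^4}.$$
For each $\alpha$, take the nodes $p\in F_\alpha^{-1}(\Lambda)$ with $\chi_\alpha(p)>0$, and give them the weights $w_p=a\chi_\alpha(p)$. The total number of nodes is at most
$$\big((1+\varepsilon)^5+o(1)\big)\frac{2t^2}{\sqrt3\,\pi}.\tag{7.1}$$

In any blow-up, $\sum w_p\delta_p$ converges to a convex combination of measures $a\sum_{p\in\Lambda'}\delta_p$. Each $\Lambda'$ is a translated lattice of covolume $a$, generated by the sides $e_1,e_2,e_3$ of a triangle with all side lengths at most $D$.

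The heights of that triangle are also at most $D$. Poisson summation, as in (3.1), gives $a\sum_{\Lambda'}k=\int k$. The proof of Lemma 4 therefore shows that
$$\Big|\sum w_pQ(p)-\int_SQ\Big|\le o(1)\|Q\|_1\qquad(Q\in\mathcal P).\tag{7.2}$$

**A sampling inequality.** Suppose that $f\in\mathcal B$ and $f=\nabla f=0$ on such a lattice $\Lambda'$. By (CL), $f$ vanishes on every line through a lattice point parallel to $e_2$ or $e_3$.

A line parallel to $e_1$ that contains no lattice point meets these two families in two distinct points per length $|e_1|$. Since $2/|e_1|>\sigma/\pi$, (CL) shows that $f$ vanishes on this line too. Hence $f=0$.

Now repeat the compactness argument for (5.2), this time with the normalization $Q^\sharp(o)=1$. For every $\varepsilon'>0$ it gives an $R$ such that, for all large $t$, all $Q\in\mathcal P$ and all $o\in S$,
$$|Q(o)|\le\varepsilon'Q^\sharp(o)+R\sum_{\operatorname{dist}(p,o)\le R}w_p\big(|Q(p)|+|\nabla Q(p)|\big).$$
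Indeed, a limit of counterexamples would be a nonzero $f\in\mathcal B$ vanishing, together with its gradient, on some lattice $\Lambda'$. Integrating over $o$ and taking $\varepsilon'$ small yields
$$\sum w_p\big(|Q(p)|+|\nabla Q(p)|\big)\ge c_2\|Q\|_1\tag{7.3}$$
for some $c_2>0$.

**The correction.** For $Q\in\mathcal P$ and $s\in(0,1)$, put
$$p'=\exp_p\big(s[\nabla Q(p)]\big),\qquad w_p'=w_p\big(1+s[Q(p)]\big)>0.$$
If $\|Q\|_1=1$, then Taylor's formula, (2.3), (2.4), (7.2) and (7.3) give
$$\sum w_p'Q(p')-\int_SQ\ge c_2s-Cs^2-o(1).$$
This is positive for a small fixed $s$ and all large $t$.

Apply Lemma 2 on $(\mathcal P,\|\cdot\|_1)$ to the functionals
$$\Lambda_Q(P)=\sum w_p'P(p')-\int_SP .$$
It gives an exact formula with positive weights, whose number of nodes is bounded by (7.1). Since $\varepsilon$ was arbitrary, Theorem B follows. ∎
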